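\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defs}{Definitions}
\newcommand{\tree}{\mathcal T}
\newcommand{\Gg}{\mathfrak G}
\newcommand{\Sch}{\mathcal S}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\Fol}{\textup{F\o l}}
\newcommand{\GS}{\overline{\overline\Gamma}}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\stab}{Stab}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}
\title{F\o lner functions and return probabilities of branch groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a fractal, regular branch group of automorphisms of the $d$-regular rooted tree. Assume that its Schreier graphs $G/P_n$ are finitely ramified, with electrical resistance of order $R^n$. We prove that the F\o lner function of $G$ is $\exp(r^{\alpha+o(1)})$ and that its return probability is $\exp(-t^{\beta+o(1)})$, where $\alpha=2\log d/\log R$ and $\beta=\log d/\log(dR)$. The same holds for some weakly branch groups, among them the Basilica group.

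For the first Grigorchuk group the F\o lner function is $\exp(r^{2+o(1)})$, and the return probability is $\exp(-\sqrt t)$ up to constant factors in the exponent.

\medskip\noindent\textsc{R\'esum\'e.} On calcule les exposants de la fonction de F\o lner et de la probabilit\'e de retour pour une classe de groupes branch\'es, \`a partir de la r\'esistance de leurs graphes de Schreier. Pour le premier groupe de Grigorchuk, ils valent $2$ et $1/2$.
\end{abstract}
\maketitle

\section{Introduction}

Bartholdi and Grigorchuk~\cite{BG1,BG2} attached to a branch group $G$ the quasi-regular representations $\rho_{G/P}$ and $\rho_{G/P_n}$, where $P$ stabilises a ray of the tree and $P_n$ stabilises its $n$th vertex. In their main examples they decomposed these representations and computed the spectra of the Hecke operators~\cite{BG3}.

Much less is known about the regular representation. Two invariants measure how well it approximates the trivial one: the F\o lner function $\Fol(r)$, and the probability $\Phi(t)$ that a random walk is at its starting point after $2t$ steps. Both have remained undetermined even for the first Grigorchuk group $\Gg$; see~\cite{Gr} for a survey of the problems on this group.

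We show that their exponents can be read from the finite graphs $G/P_n$. For $\Gg$ we obtain
\[
e^{-C\sqrt t}\le\Phi(t)\le e^{-c\sqrt t},\qquad
e^{r^{2-o(1)}}\le\Fol(r)\le e^{Cr^2}.
\]
The general formula covers all the main examples of~\cite{BG1}, the Hanoi towers group and the Basilica group. For the last one it gives $\Phi(t)=\exp(-t^{2/3+o(1)})$ and $\Fol(r)=\exp(r^{4+o(1)})$.

The new estimates are the lower bound on $\Fol$ and the upper bound on $\Phi$. They come from a renormalisation of almost invariant functions. Suppose that the generators of $G$ move a function by $\eps$, and that $G/P_n$ has resistance of order $R^n$. We show that, after a small correction, a copy of a large subgroup of $G$ placed below a vertex of level $n$ moves this function by only $O(R^{n/2}\eps)$. There are $d^n$ commuting copies, and their contributions to the entropy of the function add up.

The results are stated in Section~\ref{sec:results}, where they are also compared with earlier work. Sections~\ref{sec:upper} to~\ref{sec:hecke} contain the proofs.

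\section{Main definitions}

Let $\Sigma=\{1,\dots,d\}$ with $d\ge2$, and let $\tree$ be the rooted tree of finite words over $\Sigma$. The \emph{section} $g_{|\sigma}$ of $g\in\aut(\tree)$ at a vertex $\sigma$ is given by $g(\sigma\tau)=g(\sigma)g_{|\sigma}(\tau)$, so that $(gh)_{|\sigma}=g_{|h(\sigma)}h_{|\sigma}$. If $g$ fixes the first level, we put $\psi(g)=(g_{|1},\dots,g_{|d})$. We write $g^\sigma$ for the automorphism which acts as $g$ below $\sigma$ and fixes all other vertices.

Throughout, $G<\aut(\tree)$ is generated by a finite symmetric set $S$ whose sections lie in $S\cup\{1\}$. We assume that $G$ is transitive on each level and is \emph{fractal}: for every $\sigma$, the homomorphism $g\mapsto g_{|\sigma}$ maps $\stab_G(\sigma)$ onto $G$. In particular, if $L$ is normal in $G$, so is the group of sections $\stab_L(\sigma)_{|\sigma}$. The \emph{branching subgroup} of $G$ is
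\[
K=\{g\in G\mid g^\sigma\in G\text{ for all }\sigma\}.
\]
It is normal because $G$ is fractal, and $K^\sigma<K$ for all $\sigma$.

The \emph{Schreier graph} $\Sch_n$ has vertex set $\Sigma^n\cong G/P_n$. For each $\sigma\in\Sigma^n$ and $s\in S$ it has an edge $(\sigma,s)$ from $\sigma$ to $s(\sigma)$, whose reverse is $(s(\sigma),s^{-1})$. The \emph{label} of the path which starts at $\sigma$ and follows $s_1,\dots,s_k$ is $(s_k\cdots s_1)_{|\sigma}$, the product of the labels of its edges. An edge is \emph{regular} if its label is trivial, and \emph{singular} otherwise. Let $Z_n$ be the set of endpoints of singular edges. Energy and resistance refer to the regular edges:
\[
\mathcal E_n(\phi)=\sum_{(\sigma,s)\text{ regular}}|\phi(s(\sigma))-\phi(\sigma)|^2,
\qquad
R_n(z,z')=\sup_{\mathcal E_n(\phi)\le1}|\phi(z)-\phi(z')|^2 .
\]

\begin{defs}
\begin{enumerate}
\item $G$ is \emph{regular branch} if $K$ has finite index in $G$.
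\item $G$ is \emph{richly branched} if some subgroup of $K$ maps homomorphically onto a subgroup of finite index of $G$.
\item $G$ is \emph{finitely ramified, with resistance factor $R>1$}, if there is a constant $C$ such that, for all large $n$:
\begin{enumerate}
\item $|Z_n|\le C$;
\item for each $z\in Z_n$, the labels of the closed paths at $z$ made of singular edges form a finite group;
\item $C^{-1}R^n\le R_n(z,z')\le CR^n$ for all distinct $z,z'\in Z_n$.
\end{enumerate}
\end{enumerate}
\end{defs}

Clearly (1) implies (2). Condition (2) is introduced in order to include some groups which are only weakly branch.

The \emph{F\o lner function} and the \emph{return probability} of $G$ are
\begin{gather*}
\Fol(r)=\min\bigl\{|U| : \emptyset\ne U\subset G,\ |sU\mathbin\triangle U|\le|U|/r\text{ for all }s\in S\bigr\},\\
\Phi(t)=\mu^{*2t}(1),
\end{gather*}
where $\mu$ is a symmetric probability measure whose support is finite and generates $G$. We use the stability theorem of Pittet and Saloff-Coste~\cite{PS}. Up to constant factors in its value and in its argument, $\Phi$ does not depend on $\mu$, is unchanged on passing to a subgroup of finite index, and agrees with the continuous-time return probability $\tr e^{-t(1-\mu)}$. Here $\tr X=\langle X\delta_1,\delta_1\rangle$.

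All vector spaces are real, and groups act on their $\ell^p$ spaces by left translation. The letters $c,C$ denote positive constants which may change from line to line. They never depend on the level $n$.

\section{Main examples}

\subsection{Spinal groups}\label{ss:spinal}
Let $A$ be a transitive group of permutations of $\Sigma$, acting on the first letter of words. Fix a letter $o$ and a set $\Omega\subset\Sigma\setminus\{o\}$ of cardinality $m\ge1$. Let $B<\aut(\tree)$ be a finite group fixing the first level, such that the map $b\mapsto b_{|x}$ is
\begin{itemize}
\item an automorphism of $B$ if $x=o$;
\item an epimorphism onto $A$ if $x\in\Omega$;
\item trivial otherwise.
\end{itemize}
In this paper a \emph{spinal group} is a group $G=\langle A,B\rangle$ of this form, with $S=(A\cup B)\setminus\{1\}$. It is fractal and transitive on each level.

\begin{lem}\label{lem:spinal}
A spinal group is finitely ramified, with $R=1+1/m$.
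\end{lem}

\begin{proof}
We have $Z_n=o^{n-1}(\Omega\cup\{o\})$. The singular edges are loops, labelled in $B$ at $o^n$ and in $A$ at the other points. This gives (a) and (b).

Let $Y_n$ be the bipartite graph whose vertices are the $A$-orbits and the $B$-orbits in $\Sigma^n$, with a unit resistor between $A\sigma$ and $B\sigma$ for each $\sigma$. The points of $Z_n$ are $B$-orbits. A function on $\Sigma^n$ gives one on $Y_n$ by averaging over orbits, and a function $\phi$ on $Y_n$ gives the function $\sigma\mapsto\phi(B\sigma)$. Both operations preserve the values on $Z_n$ and multiply the energy by at most a constant. We may therefore compute resistances in $Y_n$.

In $Y_{n+1}$, the vertex $\Sigma\sigma$ is joined to $oB\sigma$, to the $m$ vertices $xA\sigma$ with $x\in\Omega$, and otherwise only to leaves. The permutations of $\Omega$ act on $Y_{n+1}$ and fix the vertices $oB\sigma$. In computing the resistance between two such vertices, we may thus identify the $m$ vertices $xA\sigma$, for each orbit $A\sigma$. After deleting the leaves we obtain $Y_n$, with each edge replaced by one resistor in series with $m$ parallel ones. Since $Z_{n+1}=oZ_n$ and $Y_1$ is a star, distinct points of $Z_n$ are at resistance $2(1+1/m)^{n-1}$ in $Y_n$.
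\end{proof}

\subsection{The groups $\Gg$ and $\tilde\Gg$}
Here $d=2$ and $A=\langle a\rangle$ has order $2$. The group $B$ is generated by $b_1,b_2,b_3$, where
\begin{align*}
\psi(b_1)&=(a,b_2),&\psi(b_2)&=(a,b_3),&\psi(b_3)&=(1,b_1)&&\text{for }\Gg,\\
\psi(b_1)&=(a,b_2),&\psi(b_2)&=(1,b_3),&\psi(b_3)&=(1,b_1)&&\text{for }\tilde\Gg.
\end{align*}
Both groups are regular branch and just-infinite, that is, their proper quotients are finite~\cite{BG1,BG2}. They are spinal with $m=1$, so $R=2$.

\subsection{The groups $\Gamma$ and $\GS$}
Here $d=3$, the group $A$ is generated by the cycle $a=(1\,2\,3)$, and $B=\langle b\rangle$ has order $3$. The Fabrykowski--Gupta group $\Gamma$ is given by $\psi(b)=(a,1,b)$, and has $R=2$. The Gupta--Sidki group $\GS$ is given by $\psi(b)=(a,a^{-1},b)$, and has $R=3/2$. Both are regular branch and just-infinite~\cite{BG1,BG2}.

\subsection{The group $\overline\Gamma$}
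With the same $a$, let $\psi(b)=(a,a,b)$. Again $R=3/2$. This group is not branch, but it is richly branched, as we now check.

Let $\overline K$ be the normal closure of $ba^{-1}$. It has index at most $3$, and so contains $\overline\Gamma'$. Put $b_i=a^iba^{-i}$. Then
\[
\psi(b_0b_1^{-1})=(ab^{-1},1,ba^{-1}),\qquad \psi(b_0b_2^{-1})=(1,ab^{-1},ba^{-1}).
\]
Conjugating these two elements by the stabiliser of the first level and taking commutators, we get $1\times1\times\overline K'<\psi(\overline K')$. Hence $\overline K'<K$. The commutator of $ba^{-1}$ and $a^{-1}b$ is $(ba)^3=b_0b_1b_2$, and its section at the vertex $3$ is $ba^{-1}$. The sections of $\overline K'$ at that vertex therefore contain $\overline K$.

\subsection{The Basilica group $\mathfrak B$}
Here $d=2$ and $S=\{a^{\pm1},b^{\pm1}\}$, with
\[
a(1\sigma)=1\sigma,\quad a(2\sigma)=2b(\sigma),\qquad b(1\sigma)=2\sigma,\quad b(2\sigma)=1a(\sigma).
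\]
This group is fractal and $\mathfrak B'<K$, see~\cite{GZ}. We have $\psi(a^{-1}b^{-1}ab)=(b,b^{-1})$ and $\psi(b^2)=(a,a)$. The sections of $\mathfrak B'$ at the vertex $1$ thus contain the normal closure of $b$, which contains $b^2$ and $a^{-1}b^{-1}ab$. So the stabiliser of the vertex $11$ in $\mathfrak B'$ maps onto $\mathfrak B$, and $\mathfrak B$ is richly branched.

Let $n\ge2$ and $z=22\dots2\in\Sigma^n$. The singular edges are $(z,a)$, $(z,b)$ and their reverses. They form a path of length two, so (a) and (b) hold. By induction, $a$ and $b$ have $2^n+1$ cycles on $\Sigma^n$ in total. The connected bipartite graph which has these cycles as vertices and $\Sigma^n$ as edges is therefore a tree, so $\Sch_n$ is a tree of cycles. The two cycles through $z$ have lengths $2^{\lfloor n/2\rfloor}$ and $2^{\lceil n/2\rceil}$. Deleting the singular edges opens them into two paths, and each remaining piece of the graph is attached to these at a single vertex. Hence (c) holds with $R=\sqrt2$.

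\subsection{The Hanoi towers group $\mathfrak H$}
Here $d=3$ and $S=\{a_1,a_2,a_3\}$, with $a_i(i\sigma)=ia_i(\sigma)$ and $a_i(j\sigma)=k\sigma$ for $\{i,j,k\}=\Sigma$. This group is fractal and regular branch~\cite{GSu}. The singular edges are three loops labelled by involutions, one at each constant word. The regular edges of $\Sch_{n+1}$ form three copies of those of $\Sch_n$, joined pairwise by one edge at their corners. By the star--triangle transformation, the resistance $r_n$ between two corners, for unit resistors, satisfies $r_{n+1}=\frac53r_n+\frac23$. Thus $\mathfrak H$ is finitely ramified with $R=5/3$.

\section{Asymptotic properties}\label{sec:results}

For a finitely ramified group, put
\[
\alpha=\frac{2\log d}{\log R},\qquad \beta=\frac{\log d}{\log(dR)}=\frac\alpha{\alpha+2}.
\]

\begin{thm}\label{thm:main}
Let $G$ be richly branched and finitely ramified. Then, as $r,t\to\infty$,
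\[
\exp(r^{\alpha-o(1)})\le\Fol(r)\le\exp(Cr^\alpha),\qquad
\exp(-Ct^\beta)\le\Phi(t)\le\exp(-t^{\beta-o(1)}).
\]
\end{thm}

For the classical examples, the error term in the return probability can be removed.

\begin{thm}\label{thm:sharp}
Let $G$ be a spinal group which is regular branch and just-infinite. Then
\[
\exp(-Ct^\beta)\le\Phi(t)\le\exp(-ct^\beta)\qquad(t\ge1).
\]
Moreover, the spectral measure $\nu$ of $\mu$ in the regular representation satisfies, for small $\lambda>0$,
\[
\exp(-C\lambda^{-\alpha/2})\le\nu([1-\lambda,1])\le\exp(-c\lambda^{-\alpha/2}).
\]
\end{thm}

The values for our examples are listed below, with decimals rounded. A sign $+$ in the last row means that Theorem~\ref{thm:sharp} applies.

\begin{center}
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{r|ccccccc|}
&$\Gg$&$\tilde\Gg$&$\Gamma$&$\overline\Gamma$&$\GS$&$\mathfrak B$&$\mathfrak H$\\\hline
Degree $d$&2&2&3&3&3&2&3\\
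Resistance factor $R$&2&2&2&$3/2$&$3/2$&$\sqrt2$&$5/3$\\
(1)\hfill\ F\o lner exponent $\alpha$&2&2&3.170&5.419&5.419&4&4.301\\
(2)\hfill\ Return exponent $\beta$&$1/2$&$1/2$&0.613&0.730&0.730&$2/3$&0.683\\
(3)\hfill\ $\log\Phi$ up to constants&$+$&$+$&$+$&?&$+$&?&?\\\hline
\end{tabular}
\end{center}

To our knowledge, neither (1) nor (2) was known for any of these groups. For $\Gg$, whose growth exponent was found in~\cite{EZ2}, Erschler and Zheng proved that the F\o lner function is at least exponential~\cite{EZ1}, and the work of Matte Bon~\cite{MB1,MB2} bounds it by $\exp(r^{2+o(1)})$. This left the interval $[1,2]$ for (1), and $[1/3,1/2]$ for (2). We do not know whether the term $o(1)$ can be removed from the lower bound on $\Fol$.

Lower bounds on $\Phi$ for groups of this kind have been obtained from the entropy of random walks, which is controlled by resistances in Schreier graphs~\cite{Br,AAMV,MNZ}. The bound $\exp(-Ct^{2/3})$ for $\mathfrak B$ is due to Bartholdi and Vir\'ag~\cite{BV}. Matte Bon, Nekrashevych and Zheng~\cite[\S1]{MNZ} raise the problem of finding sharper lower bounds, in particular for $\mathfrak B$. Theorem~\ref{thm:main} shows that the exponent $2/3$ cannot be improved.

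Several tools in the proofs are borrowed. The product vectors of Section~\ref{sec:upper} are akin to those of~\cite{JNS}. Rescaling almost invariant vectors into cocycles, and splitting cocycles along commuting subgroups, are techniques found in Shalom's work~\cite{Sh}, and in~\cite{BRS} for the Banach space version of the latter. Inequality~\eqref{eq:bessel} rests on Pisier's martingale argument~\cite{Pi}. Counting along commuting subgroups is due to Erschler~\cite{Er}, and its entropy form to Gromov~\cite{Gro}.

\section{Almost invariant vectors}\label{sec:upper}

In this section $G$ is finitely ramified. We prove the two easier inequalities of Theorem~\ref{thm:main}.

\begin{prop}\label{prop:upper}
For all large $n$ there is a non-negative unit vector $\xi\in\ell^2(G)$ with
\[
|\supp\xi|\le\exp(Cd^n),\qquad \sum_{s\in S}\|s\xi-\xi\|^2\le CR^{-n}.
\]
\end{prop}

\begin{proof}
We first construct non-negative unit vectors $\xi_\sigma\in\ell^2(G)$, for $\sigma\in\Sigma^n$, such that
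\begin{equation}\label{eq:family}
|\supp\xi_\sigma|\le C,\qquad \sum_{\sigma,s}\|s_{|\sigma}\xi_\sigma-\xi_{s(\sigma)}\|^2\le CR^{-n}.
\end{equation}
Choose a root in each component of the graph of singular edges. For $z\in Z_n$, let $\xi_z$ be the normalised indicator function of the set of labels of the singular paths from the root to $z$. This set is finite by (b). Its size is bounded, because by (a) only finitely many labelled graphs of singular edges occur. With this choice the singular edges contribute nothing to the sum in~\eqref{eq:family}.

For distinct $z,z'\in Z_n$, condition (c) gives a function of energy at most $CR^{-n}$ which is $1$ at $z$ and $0$ at $z'$. Truncate it to $[0,1]$, and let $\phi_z$ be the minimum of these functions over $z'$. Then $\mathcal E_n(\phi_z)\le CR^{-n}$. Put
\[
\eta_\sigma=\sum_{z\in Z_n}\phi_z(\sigma)\xi_z+\Bigl(1-\max_z\phi_z(\sigma)\Bigr)\delta_1,
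\qquad \xi_\sigma=\eta_\sigma/\|\eta_\sigma\|.
\]
This agrees with the previous definition on $Z_n$. All terms are non-negative, so $\|\eta_\sigma\|\ge1/2$. Normalisation is Lipschitz on such vectors, and~\eqref{eq:family} follows.

Let $G_n$ be the permutation group induced by $G$ on $\Sigma^n$; its order is at most $\exp(Cd^n)$. Let $W$ be the group of automorphisms of $\tree$ which act on $\Sigma^n$ by an element of $G_n$ and whose sections at level $n$ lie in $G$. It contains $G$. Define
\[
\Xi(w)=\prod_{\sigma\in\Sigma^n}\xi_{w(\sigma)}(w_{|\sigma})\qquad(w\in W).
\]
Then $|\supp\Xi|\le\exp(Cd^n)$ and $\|\Xi\|^2=|G_n|$. For $s\in S$,
\[
\frac{\langle s\Xi,\Xi\rangle}{\|\Xi\|^2}
=\prod_\sigma\langle s_{|\sigma}\xi_\sigma,\xi_{s(\sigma)}\rangle
\ge1-\frac12\sum_\sigma\|s_{|\sigma}\xi_\sigma-\xi_{s(\sigma)}\|^2 .
\]
Thus $\sum_s\|s\Xi-\Xi\|^2\le CR^{-n}\|\Xi\|^2$. Both sides are additive over the cosets $Gw$, so the inequality holds for a non-zero restriction of $\Xi$ to one of them.
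\end{proof}

\begin{cor}\label{cor:upper}
For $r,t\ge1$ we have $\Fol(r)\le\exp(Cr^\alpha)$ and $\Phi(t)\ge\exp(-Ct^\beta)$.
\end{cor}

\begin{proof}
By the Cauchy--Schwarz inequality, $\sum_s\|s\xi^2-\xi^2\|_1\le CR^{-n/2}$. Hence some non-empty superlevel set $U$ of $\xi^2$ satisfies $\sum_s|sU\mathbin\triangle U|\le CR^{-n/2}|U|$. Since $d^n=(R^{n/2})^\alpha$, this gives the first bound.

The measure $\mu^{*2t}$ is largest at the identity. So, for large $n$,
\[
\Phi(t)\,|\supp\xi|\ge\Phi(t)\|\xi\|_1^2\ge\langle\mu^{*2t}\xi,\xi\rangle\ge\langle\mu\xi,\xi\rangle^{2t}\ge\exp(-CtR^{-n}).
\]
Choose $n$ with $(dR)^n$ comparable to $t$.
\end{proof}

\section{Affine actions}\label{sec:affine}

In this section and the next, $G$ is richly branched and finitely ramified. We begin with one consequence of each hypothesis.

\begin{lem}\label{lem:H}
Some finitely generated subgroup $H$ of $K'=[K,K]$ maps onto a subgroup of finite index of $G$.
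\end{lem}

\begin{proof}
Choose $k\in K$ and a vertex $\sigma$ with $k(\sigma)\ne\sigma$. For $g\in K$, the commutator $g^\sigma k(g^\sigma)^{-1}k^{-1}$ lies in $K'$, fixes $\sigma$, and has section $g$ there. So a subgroup of $K'$ maps onto $K$, and a smaller one maps onto a subgroup of finite index of $G$. Lift a finite generating set of the latter.
\end{proof}

We fix such an $H$, and a finite generating set $T$ of it.

\begin{lem}\label{lem:loops}
For large $n$, the regular edges connect all vertices of $\Sch_n$. Let the edges of $\Sch_n$ be given lengths $l(e)\ge0$, invariant under reversal. Then for all $z\in Z_n$ and $h\in T$ there is a closed path at $z$ with label $h$ and length at most
\[
CR^{n/2}\Bigl(\sum_e l(e)^2\Bigr)^{1/2}.
\]
\end{lem}

\begin{proof}
Since $G$ is fractal, the labels of the singular edges generate $G$. They form one of the finitely many subsets of $S$, so $h$ is a product of a bounded number of them. As $\Sch_n$ is connected and $Z_n\ne\emptyset$, every vertex is joined to $Z_n$ by regular edges. The points of $Z_n$ are joined to each other by regular edges, by (c).

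Let $\phi(\sigma)$ be the length of a shortest regular path from $z$ to $\sigma$. Then $\mathcal E_n(\phi)\le\sum l(e)^2$, and (c) gives $\phi(z')^2\le CR^n\sum l(e)^2$ for all $z'\in Z_n$. To realise the label of a singular edge, go from $z$ to its origin by a shortest regular path, cross it, and return by a shortest regular path. A concatenation of boundedly many such loops has label $h$.
\end{proof}

Fix $1<p\le2$; constants may now depend on $p$. By~\cite{BCL}, the norm of $\ell^p$ satisfies
\begin{equation}\label{eq:convex}
\|x\|^2+(p-1)\|y\|^2\le\tfrac12\bigl(\|x+y\|^2+\|x-y\|^2\bigr).
\end{equation}
Let $V$ be any Banach space satisfying~\eqref{eq:convex}. It is uniformly convex, and hence reflexive.

We use the Alaoglu--Birkhoff mean ergodic theorem in the following form; see~\cite{BRS}. If $L$ is a group of linear isometries of a reflexive Banach space, then the closed convex hull of each orbit $Lv$ contains exactly one $L$-fixed vector $M_Lv$. The map $M_L$ is a linear projection of norm at most $1$.

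It follows that $M_Lg=M_L$ for $g\in L$, and that $M_L$ commutes with every bounded operator that commutes with $L$. Applying the theorem to a finite power of $V$, we also see that a single convex combination of elements of $L$ approximates $M_L$ on any given finite set of vectors.

Finally, apply~\eqref{eq:convex} to $x=(v+M_Lv)/2$ and $y=(v-M_Lv)/2$. Since $\|x\|\ge\|M_Lx\|=\|M_Lv\|$, we obtain
\begin{equation}\label{eq:drop}
\frac{p-1}2\,\|v-M_Lv\|^2\le\|v\|^2-\|M_Lv\|^2 .
\end{equation}

The next statement is the main step.

\begin{prop}\label{prop:affine}
There is a constant $C_0$, depending only on $G,S,T$ and $p$, such that the following holds for all large $n$. Let $G$ act by affine isometries $g\cdot v=gv+\gamma(g)$ on a Banach space $V$ satisfying~\eqref{eq:convex}, with $\|\gamma(s)\|\le1$ for $s\in S$. Then for each $\sigma\in\Sigma^n$ there is $y\in V$ with
\[
\|h^\sigma\cdot y-y\|<C_0R^{n/2}\qquad\text{for all }h\in T.
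\]
\end{prop}

\begin{proof}
\emph{Projections.} For $\sigma\in\Sigma^n$, let $N_\sigma$ be the subgroup of $G$ which fixes the subtree rooted at $\sigma$ pointwise. It commutes with $K^\sigma$, and contains $K^\tau$ for all other $\tau\in\Sigma^n$. Using the linear part of the action, put
\[
E_\sigma=(1-M_{K^\sigma})M_{N_\sigma}=M_{N_\sigma}(1-M_{K^\sigma}).
\]
Conjugation by $g\in G$ carries $K^\sigma$ to $K^{g(\sigma)}$ and $N_\sigma$ to $N_{g(\sigma)}$. Hence $gE_\sigma=E_{g(\sigma)}g$. We claim that
\begin{equation}\label{eq:bessel}
\sum_{\sigma\in\Sigma^n}\|E_\sigma v\|^2\le\frac2{p-1}\|v\|^2\qquad(v\in V).
\end{equation}
Enumerate $\Sigma^n$ as $\sigma_1,\sigma_2,\dots$, and put $v_0=v$ and $v_i=M_{K^{\sigma_i}}v_{i-1}$. Since $M_{N_\sigma}M_{K^\tau}=M_{N_\sigma}$ for $\tau\ne\sigma$, we have
\[
E_{\sigma_i}v=E_{\sigma_i}v_{i-1}=M_{N_{\sigma_i}}(v_{i-1}-v_i).
\]
Thus $\|E_{\sigma_i}v\|\le\|v_{i-1}-v_i\|$, and~\eqref{eq:bessel} follows by summing~\eqref{eq:drop}.

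\emph{Lengths.} Give the edge $(\sigma,s)$ the length $l(\sigma,s)=\|E_{s(\sigma)}\gamma(s)\|$. This is invariant under reversal, because $\gamma(s^{-1})=-s^{-1}\gamma(s)$. By~\eqref{eq:bessel},
\[
\sum_e l(e)^2\le\frac{2|S|}{p-1}.
\]
The cocycle identity gives
\[
E_{sg(\sigma)}\gamma(sg)=E_{sg(\sigma)}\gamma(s)+sE_{g(\sigma)}\gamma(g).
\]
By induction, $\|E_{g(\sigma)}\gamma(g)\|$ is at most the length of the path traced from $\sigma$ by any word representing $g$.

Fix $z\in Z_n$. By Lemma~\ref{lem:loops}, for each $h\in T$ there is $g\in\stab_G(z)$ with
\begin{equation}\label{eq:lift}
g_{|z}=h,\qquad \|E_z\gamma(g)\|\le CR^{n/2}.
\end{equation}

\emph{Removing the other sections.} Elements $k\in K^z$ and $u\in N_z$ commute, so
\begin{equation}\label{eq:commute}
(k-1)\gamma(u)=(u-1)\gamma(k).
\end{equation}
Applying $M_{N_z}$ shows that $M_{N_z}\gamma(u)$ is fixed by $K^z$. In other words, $E_z\gamma(u)=0$ for all $u\in N_z$. The element $g$ in~\eqref{eq:lift} has the form $h^zu$ with $u\in N_z$. Hence $E_z\gamma(g)=E_z\gamma(h^z)$.

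The map $M_{K^z}\gamma$ is a homomorphism from $K^z$ to the additive group of $V$. It vanishes at $h^z$, since $h\in K'$. Therefore $E_z\gamma(h^z)=M_{N_z}\gamma(h^z)$, and
\[
\|M_{N_z}\gamma(h^z)\|\le CR^{n/2}\qquad(h\in T).
\]

Choose a convex combination $\sum\theta_iu_i$ of elements of $N_z$ which approximates $M_{N_z}$ within $1$ on the vectors $\gamma(h^z)$, $h\in T$. Put $y=\sum\theta_i\gamma(u_i)$. By~\eqref{eq:commute},
\[
h^z\cdot y-y=\gamma(h^z)+\sum\theta_i(u_i-1)\gamma(h^z)=\sum\theta_iu_i\gamma(h^z).
\]
This proves the proposition for $\sigma=z$.

For any other $\sigma$, a regular path from $z$ to $\sigma$ gives $g\in G$ with $g(z)=\sigma$ and $g_{|z}=1$. Then $gh^zg^{-1}=h^\sigma$, and the point $g\cdot y$ has the required property.
\end{proof}

\begin{cor}\label{cor:correct}
For every large $n$ there is $\eps_n>0$ with the following property. Let $0<\eps<\eps_n$, and let $f\in\ell^p(G)$ be a unit vector with $\|sf-f\|\le\eps$ for all $s\in S$. Then for each $\sigma\in\Sigma^n$ there is $f_\sigma\in\ell^p(G)$ with
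\[
\|f_\sigma-f\|\le\tfrac1{32},\qquad \|h^\sigma f_\sigma-f_\sigma\|\le C_0R^{n/2}\eps\quad(h\in T).
\]
\end{cor}

\begin{proof}
Suppose that this fails for a sequence of unit vectors $f_j$ and numbers $\eps=\delta_j\to0$. We may assume that the vertex $\sigma$ is the same for all $j$.

Let $V$ be the ultrapower of $\ell^p(G)$ along a non-principal ultrafilter. It satisfies~\eqref{eq:convex}. The bounded sequences $\gamma(g)=((gf_j-f_j)/\delta_j)_j$ define a cocycle $G\to V$ with $\|\gamma(s)\|\le1$. Let the bounded sequence $(y_j)$ represent the point given by Proposition~\ref{prop:affine}. Then $f_j+\delta_jy_j$ has the required properties for all $j$ in some member of the ultrafilter. This is a contradiction.
\end{proof}

\section{Entropy and isoperimetry}

We keep $1<p\le2$, and write $\|\cdot\|$ for the $\ell^p$ norm. Put
\[
F_G(\eps)=\min\bigl\{|\supp f| : 0\ne f\in\ell^p(G),\ \|sf-f\|\le\eps\|f\|\text{ for all }s\in S\bigr\},
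\]
and define $F_H$ in the same way, using $T$. Indicator functions show that
\begin{equation}\label{eq:folF}
F_G(r^{-1/p})\le\Fol(r)<\infty .
\end{equation}
Since $G$ is infinite, any set of $k$ elements is moved off itself by an element of length at most $k^2$. So $F_G(\eps)\to\infty$ as $\eps\to0$. We also have
\begin{equation}\label{eq:GH}
F_G(C\eps)\le CF_H(\eps).
\end{equation}
Indeed, let $G_0$ be the subgroup of finite index onto which $H$ maps. Push a function forward from $H$ to $G_0$ by taking its $\ell^p$ norm on each fibre. This preserves its norm, and increases neither the size of its support nor its displacements. Then add up its translates by a transversal of $G/G_0$.

\begin{prop}\label{prop:rec}
There is a constant $C_1\ge1$ such that, for every large $n$ and all $\eps$ sufficiently small in terms of $n$,
\[
\log F_G(\eps)\ge\frac{d^n}8\log F_G(C_1R^{n/2}\eps).
\]
\end{prop}

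\begin{proof}
Let $f$ be a unit vector realising $F_G(\eps)$, and let $\mathbf g$ be a random element of $G$ with law $\pi=|f|^p$. The groups $H^\sigma$, for $\sigma\in\Sigma^n$, generate their direct product in $G$. Write $\mathbf g=(\prod_\sigma\mathbf h_\sigma^\sigma)\,\mathbf g_0$, with $\mathbf g_0$ in a fixed transversal of this product. Knowing the coset $H^\sigma\mathbf g$ amounts to knowing $\mathbf g_0$ and all $\mathbf h_\tau$ with $\tau\ne\sigma$. Conditioning decreases Shannon entropy, so the chain rule gives
\begin{equation}\label{eq:chain}
\log F_G(\eps)\ge\Ent(\mathbf g)\ge\sum_{\sigma\in\Sigma^n}\Ent(\mathbf g\mid H^\sigma\mathbf g).
\end{equation}

Fix $\sigma$, take $f_\sigma$ from Corollary~\ref{cor:correct}, and put $\eps'=C_0R^{n/2}\eps$. For a coset $Y=H^\sigma g$ with $\pi(Y)>0$, let $\varphi$ and $\varphi'$ be the restrictions of $f$ and $f_\sigma$ to $Y$, divided by $\pi(Y)^{1/p}$. We regard them as functions on $H$; note that $\|\varphi\|=1$. By Markov's inequality, applied twice, the cosets for which
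\[
\|\varphi-\varphi'\|^p\le4\cdot32^{-p}
\qquad\text{and}\qquad
\sum_{h\in T}\|h\varphi'-\varphi'\|^p\le4|T|(\eps')^p
\]
have total $\pi$-measure at least $1/2$. Consider one of them. Then $\|\varphi-\varphi'\|\le1/8$, and $\|h\varphi'-\varphi'\|\le4|T|\eps'$ for $h\in T$.

Let $\theta$ be the entropy of $|\varphi|^p$. The set $U=\{|\varphi|^p\ge e^{-2\theta}\}$ has at most $e^{2\theta}$ elements. By Markov's inequality it carries at least half of $|\varphi|^p$, so $\|\varphi'\mathbf 1_U\|\ge3/8$. Put
\[
\varphi''=\bigl(|\varphi'|-\tfrac18|U|^{-1/p}\bigr)_+ .
\]
Then $\|\varphi''\|\ge1/4$ and $\|h\varphi''-\varphi''\|\le4|T|\eps'$. Since $\|\varphi'\|\le9/8$, we also have $|\supp\varphi''|\le9^p|U|$. It follows that
\[
F_H(16|T|\eps')\le81e^{2\theta}.
\]

Averaging over the cosets and using~\eqref{eq:GH}, we get
\[
\Ent(\mathbf g\mid H^\sigma\mathbf g)\ge\tfrac14\log F_G(C_1R^{n/2}\eps)-C.
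\]
For small $\eps$, the right-hand side is at least $\frac18\log F_G(C_1R^{n/2}\eps)$. Insert this in~\eqref{eq:chain}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Two of the four inequalities are Corollary~\ref{cor:upper}.

Fix a large $n$ and put $q=C_1R^{n/2}$. For $\eps_0$ small enough, Proposition~\ref{prop:rec} gives $\log F_G(q^{-j}\eps_0)\ge(d^n/8)^j$ for all $j\ge0$. Since $F_G$ is monotone,
\[
\liminf_{\eps\to0}\frac{\log\log F_G(\eps)}{\log(1/\eps)}\ge\frac{\log(d^n/8)}{\log(C_1R^{n/2})}.
\]
The constant $C_1$ does not depend on $n$. Letting $n\to\infty$, we obtain
\begin{equation}\label{eq:profile}
\log F_G(\eps)\ge\eps^{-\alpha+o(1)}\qquad\text{for each }p\in(1,2].
\end{equation}
By~\eqref{eq:folF}, $\log\Fol(r)\ge r^{\alpha/p-o(1)}$. Letting $p\to1$ gives the lower bound on $\Fol$.

The bound on $\Phi$ follows from the case $p=2$ by Nash's argument, which we recall. Let $\mu$ be uniform on $S$, and put $f_t=e^{-t(1-\mu)}\delta_1$ and $u(t)=\|f_t\|_2^2=\tr e^{-2t(1-\mu)}$. The function $(f_t-u/4)_+$ has at most $4/u$ points in its support, and squared norm at least $u/2$. Its displacements are at most those of $f_t$. So, for each $0<\alpha'<\alpha$, inequality~\eqref{eq:profile} yields
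\[
-u'(t)=\frac1{|S|}\sum_{s\in S}\|sf_t-f_t\|_2^2\ge c\,u\,\bigl(\log(4/u)\bigr)^{-2/\alpha'}.
\]
Integration gives $\log(4/u(t))\ge ct^{\alpha'/(\alpha'+2)}$. Now let $\alpha'\to\alpha$ and apply the stability theorem.
\end{proof}

\section{Hecke operators and spectral measures}\label{sec:hecke}

The preceding argument loses a constant factor at each step. To prove Theorem~\ref{thm:sharp}, we descend one level at a time in $\ell^2$, with summable errors.

Let $G=\langle A,B\rangle$ be as in that theorem. Its stabiliser $G_*$ of the first level is generated by the conjugates $aBa^{-1}$, $a\in A$. We identify $G_*$, through $\psi$, with a subgroup of $G^\Sigma=\prod_{x\in\Sigma}G^x$. It projects onto each factor and contains every $K^x$. In particular its index $k$ in $G^\Sigma$ is finite.

Let $e_A,e_B\in\R[G]$ be the averages over $A$ and $B$; they act as orthogonal projections. Write $e_B^a=ae_Ba^{-1}$, and let $\E$ denote the average over $a\in A$. We use the operators
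\[
\Delta=2-e_A-e_B,\qquad w=e_A-e_B,\qquad \Lambda=\E(1-e_B^a)\in\R[G_*].
\]
Note that $w^2=\Delta(2-\Delta)$. Let $\Delta_x$ and $w_x$ be the copies of $\Delta$ and $w$ in $\R[G^x]$, and put $D=\sum_x\Delta_x$. For a positive element $X$ of a group ring, let $N_X(\lambda)=\tr\mathbf 1_{[0,\lambda]}(X)$ be its spectral distribution function.

\begin{lem}\label{lem:two}
$N_{2\Delta}(\lambda)\le N_\Lambda(\lambda)$ for all $\lambda\ge0$.
\end{lem}

\begin{proof}
Since $\Lambda\le1$, we may assume $\lambda<1$. Let $\Pi=\mathbf 1_{[0,\lambda]}(2\Delta)$. Then $\tr(\Pi(1-e_A))\le\tr(\Pi\Delta)\le\frac12\tr\Pi$, and $\Pi\le\mathbf 1_{[0,\lambda]}(w^2)$. Both $w^2$ and $\Lambda$ commute with $e_A$, and $e_Aw^2=e_A-e_Ae_Be_A=e_A\Lambda$. Hence
\[
\tr\Pi\le2\tr(e_A\Pi)\le2\tr\bigl(e_A\mathbf 1_{[0,\lambda]}(\Lambda)\bigr)=\frac2{|A|}N_\Lambda(\lambda)\le N_\Lambda(\lambda).
\]
The equality holds because $A\cap G_*=1$.
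\end{proof}

Let $I(L)$ denote the augmentation ideal of $\R[L]$.

\begin{lem}\label{lem:ideal}
$I(G)=I(K)I(G)+\R[G]\Delta$.
\end{lem}

\begin{proof}
In the finite group $G/K$, the Laplacian $\Delta$ is invertible on the augmentation ideal. Therefore $I(G)=I(K)\R[G]+\R[G]\Delta$, and it remains to see that $I(K)\subset I(K)I(G)$. The normal subgroup $K'$ is non-trivial by Lemma~\ref{lem:H}, so it has finite index, as $G$ is just-infinite. Thus $I(K)/I(K)^2\cong(K/K')\otimes\R=0$.
\end{proof}

\begin{prop}\label{prop:onestep}
For all sufficiently small $\lambda>0$,
\[
N_\Lambda(\lambda)\le k\,N_{2D}\bigl(dR\lambda(1+C\lambda^{1/4})\bigr).
\]
\end{prop}

\begin{proof}
Let $\xi\in\ell^2(G_*)\subset\ell^2(G^\Sigma)$ be a unit vector in the range of $\mathbf 1_{[0,\lambda]}(\Lambda)$. Only finitely many elements of group rings occur below, and they do not depend on $\lambda$ or $\xi$. Constants may depend on them.

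\emph{Smoothing.} Let $g_1,\dots,g_k$ be a transversal of $G^\Sigma/G_*$, and put
\[
\tilde\xi=\sum_ig_i\xi,\qquad u=\mathbf 1_{[0,\lambda^{3/4}]}(D)\,\tilde\xi .
\]
Each element of $I(G_*)$ sends $\xi$ to a vector of norm $O(\lambda^{1/2})$. Since $G^\Sigma$ permutes the cosets $g_iG_*$, it follows that $\langle D\tilde\xi,\tilde\xi\rangle=O(\lambda)$. As $\|\tilde\xi\|^2=k$, we get
\begin{equation}\label{eq:norm}
\|u\|^2=k-O(\lambda^{1/4}).
\end{equation}
The norms of $D^{1/2}u$, $Du$ and $D^{3/2}u$ are $O(\lambda^{1/2})$, $O(\lambda^{7/8})$ and $O(\lambda^{5/4})$ respectively. The $\Delta_x$ commute and satisfy $0\le\Delta_x\le D$. So, for $f\in I(G^\Sigma)$,
\begin{equation}\label{eq:sizes}
\|fu\|=O(\lambda^{1/2}),\qquad\|\Delta_xu\|=O(\lambda^{7/8}),\qquad\|f\Delta_xu\|=O(\lambda^{5/4}).
\end{equation}

Put $I_x=I(G^x)$ and $I_x'=I(\prod_{y\ne x}G^y)$. For $f\in I_x$ and $f'\in I'_x$, the inequalities $f^*f\le C\Delta_x$ and $(f')^*f'\le C(D-\Delta_x)$ concern different tensor factors, so they may be multiplied. This gives
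\begin{equation}\label{eq:mixed}
\|ff'u\|\le C\|Du\|=O(\lambda^{7/8}).
\end{equation}

\emph{Four estimates.} Write $\approx$ for equality up to $O(\lambda^{5/4})$. Let $\chi$ be multiplication by the indicator function of $G_*$; it commutes with the action of $G_*$. We claim that, for $f\in I_x$, $f'\in I_x'$ and $y\ne x$,
\begin{align}
\langle\xi,ff'u\rangle&\approx0,&\langle\chi w_xu,w_yu\rangle&\approx0,\label{eq:cross}\\
\langle\xi,w_x^2u\rangle&\approx\tfrac1k\|w_xu\|^2,&\|\chi w_xu\|^2&\approx\tfrac1k\|w_xu\|^2.\label{eq:diag}
\end{align}
By Lemma~\ref{lem:ideal}, we can write $f=\sum q_if_i+f_0\Delta_x$, with $q_i\in I(K^x)$, $f_i\in I_x$ and $f_0\in\R[G^x]$. Then
\begin{align*}
\langle\xi,ff'u\rangle&=\sum\langle q_i^*\xi,f_if'u\rangle+\langle\xi,f'f_0\Delta_xu\rangle,\\
\langle\chi fu,w_yu\rangle&=\sum\langle\chi f_iu,q_i^*w_yu\rangle+\langle\chi f_0\Delta_xu,w_yu\rangle .
\end{align*}
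We have $\|q_i^*\xi\|=O(\lambda^{1/2})$, because $K^x<G_*$. By~\eqref{eq:sizes} and~\eqref{eq:mixed}, every term on the right is $O(\lambda^{5/4})$. This proves~\eqref{eq:cross}.

Next, $\|(g_i^{-1}-1)w_x^2u\|=O(\lambda^{5/4})$ by~\eqref{eq:sizes}. Hence $k\langle\xi,w_x^2u\rangle\approx\langle\tilde\xi,w_x^2u\rangle$. The right-hand side equals $\|w_xu\|^2$, since $w_x^2$ commutes with $D$.

Finally, each coset of $G_*$ has a representative $g$ in $\prod_{y\ne x}G^y$. The restriction of $w_xu$ to $gG_*$ has norm $\|\chi g^{-1}w_xu\|$, which is $\|\chi w_xu\|+O(\lambda^{7/8})$ by~\eqref{eq:mixed}. Squaring and summing over the cosets completes the proof of~\eqref{eq:diag}.

\emph{A test current.} Define $\iota\colon\Sigma\to\R$ by $\iota(o)=d$, by $\iota(x)=-d/m$ for $x\in\Omega$, and by $\iota(x)=0$ otherwise. For every $x$,
\[
\E\,\iota(a^{-1}x)=0,\qquad \E\,\iota(a^{-1}x)^2=d(1+1/m)=dR.
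\]
Put
\[
J_a=\sum_x\iota(a^{-1}x)\,w_xu,\qquad Q=\frac1k\sum_x\|w_xu\|^2 .
\]
By~\eqref{eq:cross} and~\eqref{eq:diag}, $\E\|\chi J_a\|^2\approx dRQ$.

By the first part of~\eqref{eq:cross}, the number $\langle\xi,e_B^aw_xu\rangle$ changes by $O(\lambda^{5/4})$ if we replace each element of $aBa^{-1}$ by its coordinate in $G^x$. This replaces $e_B^a$ by the copy in $G^x$ of $e_B$ if $a^{-1}x=o$, and by the copy of $e_A$ if $a^{-1}x\in\Omega$. Since $\E J_a=0$, we obtain
\[
\E\langle(1-e_B^a)\xi,J_a\rangle=-\E\langle\xi,e_B^aJ_a\rangle\approx\sum_x\langle\xi,w_x^2u\rangle\approx Q .
\]
The vectors $(1-e_B^a)\xi$ are supported in $G_*$, and $\E\|(1-e_B^a)\xi\|^2=\langle\Lambda\xi,\xi\rangle\le\lambda$. So the left-hand side is at most
\[
\frac{dR\lambda}2+\frac{\E\|\chi J_a\|^2}{2dR}\approx\frac{dR\lambda}2+\frac Q2 .
\]
Therefore $Q\le dR\lambda+O(\lambda^{5/4})$.

\emph{Counting dimensions.} We have $\langle2Du,u\rangle=kQ+\sum_x\|\Delta_xu\|^2\approx kQ$. With~\eqref{eq:norm}, this gives, for small $\lambda$,
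\[
u\ne0,\qquad\langle2Du,u\rangle\le\lambda'\|u\|^2,\qquad\text{where }\lambda'=dR\lambda(1+C\lambda^{1/4}).
\]
The bounded linear map $\xi\mapsto\mathbf 1_{[0,\lambda']}(2D)\,u$ is thus injective on $\mathbf 1_{[0,\lambda]}(\Lambda)\ell^2(G_*)$. It commutes with right translations by $G_*$. The von Neumann dimensions over $G_*$ of its source and target are $N_\Lambda(\lambda)$ and $kN_{2D}(\lambda')$, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
The lower bound on $\Phi$ is Corollary~\ref{cor:upper}. For the upper bound, the stability theorem allows us to replace $\Phi$ by $\Psi(t)=\tr e^{-t\Lambda}$, which is a continuous-time return probability on $G_*$. It decreases to $0$, since $G_*$ is infinite.

Recall that $\tr e^{-tX}=t\int_0^\infty e^{-t\lambda}N_X(\lambda)\,d\lambda$. By Lemma~\ref{lem:two},
\[
\tr e^{-2tD}=(\tr e^{-2t\Delta})^d\le\Psi(t)^d .
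\]
For large $t$, put $\kappa(t)=dR\,(1+Ct^{(\beta-1)/4})$. Proposition~\ref{prop:onestep} gives $N_\Lambda(\lambda)\le kN_{2D}(\kappa(t)\lambda)$ for $\lambda\le t^{\beta-1}$. Splitting the integral at $\lambda=t^{\beta-1}$, we find
\begin{equation}\label{eq:heat}
\Psi(\kappa(t)t)\le k\Psi(t)^d+\exp(-t^\beta).
\end{equation}

Take $t_0$ large and put $t_{j+1}=\kappa(t_j)t_j$. Then $t_j\ge(dR)^jt_0$, so $t_j^\beta\ge d^jt_0^\beta$. Since $\beta<1$, the series $\sum t_j^{(\beta-1)/4}$ converges, and so $t_j\le C(dR)^j$.

We claim that $\Psi(t_j)\le\frac1{2k}\exp(-d^j)$. This holds for $j=0$ if $t_0$ is large. If it holds for $j$ and $t_0^\beta\ge d+\log(4k)$, then at $t=t_j$ each term on the right of~\eqref{eq:heat} is at most $\frac1{4k}\exp(-d^{j+1})$. The claim follows by induction. By monotonicity, $\Psi(t)\le\exp(-ct^\beta)$ for large $t$.

For the spectral measure, note that
\[
e^{-t\lambda}\,\nu([1-\lambda,1])\le\tr e^{-t(1-\mu)}\le\nu([1-\lambda,1])+e^{-t\lambda}.
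\]
For large $t$, the middle term lies between $\exp(-Ct^\beta)$ and $\exp(-ct^\beta)$. Take $t^{1-\beta}$ to be a small multiple of $1/\lambda$ in the first inequality, and a large multiple in the second. Since $\beta/(1-\beta)=\alpha/2$, this gives the stated bounds.
\end{proof}

\end{document}
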